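\documentclass[10pt, reqno]{amsart}
\usepackage[a4paper, centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\BB}{\mathrm{BB}}
\newcommand{\Fl}{\mathcal F\!\ell}
\newcommand{\BdR}{B_{\mathrm{dR}}^+}
\newcommand{\pf}{\mathrm{pf}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\bbA}{\mathbb A}
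\newcommand{\bbD}{\mathbb D}
\newcommand{\bbI}{\mathbb I}
\newcommand{\bbM}{\mathbb M}
\newcommand{\bbP}{\mathbb P}
\newcommand{\calE}{\mathcal E}
\newcommand{\calG}{\mathcal G}
\newcommand{\calH}{\mathcal H}
\newcommand{\calL}{\mathcal L}
\newcommand{\calN}{\mathcal N}
\newcommand{\calO}{\mathcal O}
\newcommand{\calR}{\mathcal R}
\newcommand{\calX}{\mathcal X}
\newcommand{\calZ}{\mathcal Z}
\newcommand{\scrA}{\mathscr A}
\newcommand{\scrF}{\mathscr F}
\newcommand{\scrL}{\mathscr L}

\begin{document}

\title{Local models for period domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the representability conjecture of Scholze--Weinstein from minuscule to arbitrary cocharacters $\mu$. For every parahoric group scheme $\mathcal G$, the closure in the v-sheaf local model $\mathbb M_{\mathcal G,\mu}$ of a Griffiths transversal subvariety of the flag variety is a flat projective scheme. These are the only schemes in $\mathbb M_{\mathcal G,\mu}$ that are flat, projective and generically contained in the Schubert cell. For subvarieties with good reduction, we compute the special fiber and the stalks of nearby cycles from an explicit variety in characteristic $p$.
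\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A local model is a degeneration of the flag variety of a cocharacter $\mu$ over a ring of $p$-adic integers, prescribed by a parahoric group scheme $\calG$. For minuscule $\mu$, such degenerations govern the bad reduction of Shimura varieties. They were first written down as moduli spaces of lattice chains \cite{RZ96}, and later as closures in affine Grassmannians \cite{PZ13}.

Scholze--Weinstein gave a definition that involves no choices and makes sense for every $\mu$. It produces a v-sheaf $\bbM_{\calG,\mu}$, which they conjectured to be a projective scheme when $\mu$ is minuscule \cite[Conjecture~21.4.1]{SW20}. Ansch\"utz--Gleason--Louren\c{c}o--Richarz \cite{AGLR22} proved this by matching the v-sheaf with a scheme built from the structure theory of the group. Normality was completed in \cite{GL22}.

For arbitrary $\mu$, Louren\c{c}o--Richarz--Viehmann--Wedhorn \cite{LRVW26} recently cut out $\bbM_{\calG,\mu}$ by finitely many inclusions of lattices, under mild assumptions on the group. This determines its points. It does not provide a scheme, and over a $p$-adic field no scheme represents $\bbM_{\calG,\mu}$ unless $\mu$ is minuscule. Yet most families of algebraic varieties have non-minuscule Hodge type.

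Over the complex numbers, such a family does not fill out its period domain. It moves along a subvariety satisfying Griffiths transversality. In this paper we show that the algebraic subvarieties with this property have local models in the category of schemes, for all groups, all parahoric levels and all primes.

\subsection*{Definition of the local model}
Let $F$ be a finite extension of $\mathbb Q_p$ with ring of integers $O$. Fix a connected reductive $F$-group $G$, a parahoric model $\calG$, and a conjugacy class $\mu$ of geometric cocharacters with reflex field $E$. The flag variety $\scrF_\mu$ over $E$ parametrizes increasing tensor filtrations $\Fil_\bullet$ of type $\mu$ on the representations of $G$. It receives the Bia\l{}ynicki-Birula map
\[
\BB\colon \Gr^\circ_{G,\mu}\longrightarrow \scrF_\mu^\diamondsuit
\]
from the Schubert cell in the $\BdR$-affine Grassmannian. Let $K$ be a finite extension of $E$ or of $\breve E$, with residue field $\kappa$.

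A map from a smooth $K$-variety $U$ to $\scrF_\mu$ is \emph{horizontal} if
\begin{equation}\label{griffiths}
d(\Fil_jV)\subset \Fil_{j+1}V\otimes\Omega^1_U\qquad\text{for all $j$ and all representations $V$.}
\end{equation}
A reduced closed subscheme $X\subset\scrF_{\mu,K}$ is a \emph{horizontal subvariety} if its smooth locus is horizontal. In this case $\BB$ has a unique section $\iota$ over $X^\diamondsuit$, see Proposition~\ref{section prop}.

\begin{definition}
The \emph{v-sheaf local model} $\bbM_{\calG,X}$ of a horizontal subvariety $X$ is the closure of $\iota(X^\diamondsuit)$ in $\bbM_{\calG,\mu,O_K}$.
\end{definition}

If $\mu$ is minuscule, then $X=\scrF_\mu$ is horizontal and we recover $\bbM_{\calG,\mu}$. Further examples are the curve of osculating flags of any projective curve, the conormal variety of any projective variety, and the horizontal Schubert varieties classified by Robles \cite{Rob14}.

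\subsection*{Main result}
A closed embedding $\rho\colon\calG\to\GL_n$ determines two ample line bundles. On $X$ we have the Griffiths bundle $\calL$, the product of the determinants of the quotients $F^n/\Fil_j$. On the special fiber of $\bbM_{\calG,\mu}$, which lies in a Witt vector affine flag variety, we have the determinant bundle $\calN$ of Bhatt--Scholze \cite{BS17}.

\begin{theorem}[Theorem~\ref{main theorem}]\label{main intro}
For every parahoric model $\calG$, every $\mu$, and every horizontal subvariety $X\subset\scrF_{\mu,K}$, the v-sheaf $\bbM_{\calG,X}$ is represented by a flat projective $O_K$-scheme $M_{\calG,X}$ with generic fiber $X$. One can choose $M_{\calG,X}$ with an ample line bundle that restricts to $\calL^{e}$ on $X$ and to $\calN^{e}$ on the perfection of the special fiber, for some $e\geq 1$.
\end{theorem}

In particular, an equidimensional $X$ specializes to an equidimensional subvariety of the admissible locus, of the same dimension. For minuscule $\mu$, we obtain a new proof of the representability theorem of \cite{AGLR22}. It has no case distinctions, and it uses Bruhat--Tits theory only through the properness of $\bbM_{\calG,\mu}$.

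Horizontality is also necessary, which gives an analogue of Chow's theorem.

\begin{corollary}[Section~\ref{proof section}]\label{chow intro}
Let $\bbM\subset\bbM_{\calG,\mu,O_K}$ be a closed sub-v-sheaf that is the closure of its generic fiber $\bbM_K$. Assume that $\bbM_K$ lies in the Schubert cell. Then the following are equivalent:
\begin{enumerate}
\item $\bbM_K$ is represented by a proper rigid space;
\item $\bbM$ is represented by a flat projective $O_K$-scheme;
\item $\bbM=\bbM_{\calG,X}$ for a horizontal subvariety $X$.
\end{enumerate}
\end{corollary}

\subsection*{Special fibers and singularities}
Suppose that $G$ has a reductive model $\calH$ over $O$, and that $\calG$ is the parahoric attached to a parabolic subgroup $Q$ of its special fiber. This includes the Iwahori level. Let $\calX\subset\scrF_{\mu,\breve O}$ be a smooth closed subscheme whose generic fiber $X$ is horizontal, and let $\bar k$ be the residue field of $\breve O$.

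The Rees construction $V\mapsto\sum_js^j\Fil_jV[s]$ defines an $\calH$-torsor $\calR$ on $\calX\times\bbA^1$ that is trivialized where $s\neq0$. The trivialization gives a section of the flag bundle $\calR/Q$ over $\calX_{\bar k}\times\mathbb G_m$. We denote its closure by
\[
M^\flat\subset \calR/Q,\qquad s\colon M^\flat\to\bbA^1_{\bar k}.
\]
This is a blow-up of $\calX_{\bar k}\times\bbA^1$ that depends only on the reduction of $\calX$.

\begin{theorem}[Theorem~\ref{tilting theorem}]\label{tilting intro}
The special fiber of $M_{\calG,X}$ and the zero fiber of $M^\flat$ have isomorphic perfections, Zariski locally over $\calX_{\bar k}$. At corresponding points, their nearby cycles have isomorphic stalks. If the zero fiber of $M^\flat$ is reduced, then $M_{\calG,X}$ can be chosen to be normal.
\end{theorem}

For minuscule $\mu$, related descriptions through the wonderful compactification go back to Faltings \cite{Fal97} and He \cite{He13}.

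\begin{example}
Let $G=\GL_3$ and $\mu=(2,1,0)$. A smooth plane curve over $\breve O$ defines a horizontal curve $\calX$, with $\Fil_0$ the point and $\Fil_1$ the tangent line. Let $Q$ be the stabilizer of a point $v\in\bbP^2(\bar k)$. Write $v=a_0e_0+a_1e_1+a_2e_2$ in a local basis adapted to the filtration. The Rees module has basis $e_0,se_1,s^2e_2$, so $M^\flat$ is the blow-up of the ideal $(s^2a_0,sa_1,a_2)$.

If $v$ does not lie on the curve, this ideal is $(s,a_2)$. Unless all tangent lines pass through $v$, the special fiber of $M_{\calG,X}$ is then the curve with a line attached at each point whose tangent contains $v$. If $v$ is a point of the curve that is not a flex, then the ideal is $(u,s)^2$ near $v$, for a local coordinate $u$, and the component attached at $v$ is a conic.
\end{example}

\subsection*{Determinants and formal models}
We outline the proof of Theorem~\ref{main intro}. No candidate for $M_{\calG,X}$ is available in advance, so we construct its projective coordinates.

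At each geometric point of $X$, the $\BdR$-lattice given by $\iota$ has a canonical form over $A_{\mathrm{inf}}$. Its determinant is an integral structure on the fiber of $\calL$ whose reduction is the fiber of $\calN$. In Section~\ref{determinant section} we show that a power of these integral structures comes from a line bundle $\scrL$ on some projective model $\calZ$ of $X$. By \cite{BS17}, this line bundle is semiample on the special fiber of $\calZ$.

In Section~\ref{representability section} we lift $p$-power powers of the projective coordinates of the Witt vector Grassmannian to sections on $\calZ$. The lifting argument is that of Keel \cite{Kee99}, which Witaszek \cite{Wit22} carried over to mixed characteristic. The image of $\calZ$ under the resulting linear system is $M_{\calG,X}$. We identify it with $\bbM_{\calG,X}$ by comparing specialization maps, following the principle of \cite{Gle20,AGLR22}.

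\begin{remark}
Three questions are not treated here. We do not classify rigid subspaces that meet several Schubert cells. We do not describe the special fiber outside the setting of Theorem~\ref{tilting intro}. We also do not study the scheme structure that the lattice conditions of \cite{LRVW26} define.
\end{remark}

\section{Notation and recollections}

We keep the notation of the introduction. Let $\pi$ and $\varpi$ be uniformizers of $F$ and $K$, and let $C$ be a completed algebraic closure of $K$.

\subsection{Filtrations}\label{filtrations}
A cocharacter in the class $\mu$ defines the filtration in which $\Fil_jV$ is the sum of the weight spaces of weight at most $j$. The variety $\scrF_\mu$ is its conjugacy class. Let $A$ be a ring with a non-zero-divisor $\xi$. A point $y\in\scrF_\mu(A)$ defines a torsor $\calE_y=(y,\xi)^*\calR$ over $A$, trivialized over $A[\xi^{-1}]$. Its lattice in a representation $V$ is
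\begin{equation}\label{rees lattice}
\sum_j\xi^j\,y^*\Fil_jV\subset V\otimes A[\xi^{-1}].
\end{equation}
We use this for the group $G$ when $A$ is a $K$-algebra, and for a reductive model $\calH$ when $A$ is an $\breve O$-algebra.

\subsection{Period rings and Grassmannians}\label{period rings}
For a perfectoid Huber pair $(R,R^+)$ over $K$, put
\[
A(R^+)=W_O(R^{\flat+}),\qquad \bar R=R^+/R^{\circ\circ}=R^{\flat+}/R^{\flat\circ\circ}.
\]
Let $\xi$ generate the kernel of $\theta\colon A(R^+)\to R^+$. The ring $\bar R$ is a perfect $\kappa$-algebra, and $A(R^+)\to W_O(\bar R)$ sends $\xi$ to a unit multiple of $\pi$. The $\xi$-adic completion $\BdR(R)$ of $A(R^+)[\pi^{-1}]$ is a $K$-algebra by Hensel's lemma. Geometric points are maps from $\Spa(C',C'^+)$ with $C'$ algebraically closed, and we write $\bar C'=C'^+/C'^{\circ\circ}$.

The Beilinson--Drinfeld Grassmannian $\Gr_\calG\to\Spd O$ is ind-proper \cite[Theorem~21.2.1]{SW20}. Its special fiber is attached to the Witt vector affine flag variety $\Fl_\calG$. The proper v-sheaf $\bbM_{\calG,\mu}$ is the closure of $\Gr^\circ_{G,\mu}$ in $\Gr_{\calG,O_E}$.

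A $\calG$-torsor over $A(R^+)$ with a trivialization over $A(R^+)[\xi^{-1}]$ defines a map $\Spd(R^+)\to\Gr_{\calG,O_K}$. On the generic fiber it is given by base change to $\BdR(R)$, and on the special fiber by base change to $W_O(\bar R)$.

For $\GL_n$, the map $\BB$ sends a lattice $L\subset\BdR(R)[\xi^{-1}]^n$ to the filtration whose $j$-th step is the image of $\xi^{-j}L\cap\BdR(R)^n$ in $R^n$; see \cite[Proposition~19.4.2]{SW20}.

\subsection{The v-sheaf of a projective scheme}
For a flat projective $O_K$-scheme $M$, the v-sheaf $M^\diamondsuit$ is proper over $\Spd O_K$ and has dense generic fiber. It does not change under universal homeomorphisms. A map from a proper v-sheaf to a separated one is a closed immersion if it is injective on geometric points. For these facts, see \cite[Section~2]{AGLR22}.

\begin{lemma}\label{integral points}
Let $S=\Spa(R,R^+)$ be a totally disconnected perfectoid space over $K$, and let $P\subset\bbP^r_{R^+}$ be a closed subscheme. Every $S$-valued point of the generic fiber of $P$ comes from a unique element of $P(R^+)$.
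\end{lemma}
\begin{proof}
The loci where one homogeneous coordinate has maximal absolute value form an open cover of $S$. It is refined by a partition into open and closed subsets, which gives an $R^+$-point of $\bbP^r$. This point lies in $P$, and it is unique, because $R^+\subset R$.
\end{proof}

\begin{lemma}\label{v-cover}
Let $M$ be a flat projective $O_K$-scheme, and let $S=\Spa(R,R^+)\to M_K^\diamondsuit$ be a surjection with $S$ totally disconnected. Then the induced map $\Spd(R^+)\to M^\diamondsuit$ is a v-cover.
\end{lemma}
\begin{proof}
The map is quasi-compact. By \cite[Lemma~12.11]{Sch17}, it suffices to lift geometric points after a field extension. In characteristic zero this is the assumption.

Consider a point $\Spec C'^+\to M_\kappa$. By flatness, the image of its generic point has a generization in $M_K$. Composing valuations, and enlarging $C'$, we write $C'^+$ as a quotient of a $\varpi$-torsion-free valuation ring $W$ over $M$. We may assume that $W$ is $\varpi$-adically complete. It then defines a point of $M_K^\diamondsuit$, which lifts to $S$. So there is a map $R^+\to W'$ over $M$, for some faithfully flat extension $W'$ of $W$. The quotient of $W'$ by a prime above the kernel of $W\to C'^+$ is a faithfully flat valuation ring over $C'^+$. Its completion gives the required lift.
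\end{proof}

\section{Horizontal subvarieties}

In this section we identify the proper rigid subspaces of the Schubert cell. The arguments are a version of Scholze's construction of $\mathbb B_{\mathrm{dR}}^+$-local systems from filtered connections \cite[Section~7]{Sch13}. The relation between $\BB$ and Griffiths transversality is also established by Howe--Klevdal \cite{HK23}. We include proofs, since we need singular subvarieties and an integral statement.

\subsection{Lifting to the Schubert cell}

\begin{lemma}\label{taylor}
Let $U$ be a smooth scheme over $K$, or over $\breve O$ in the presence of a reductive model. Let $U\to\scrF_\mu$ be a map that is horizontal on the generic fiber. Let $(A,\xi)$ be as in Section~\ref{filtrations}. If $y,y'\in U(A)$ agree modulo $\xi$, then $\calE_y=\calE_{y'}$ as torsors with a trivialization over $A[\xi^{-1}]$.
\end{lemma}
\begin{proof}
It suffices to compare the lattices \eqref{rees lattice} in a faithful representation $V$. After a shift, $\Fil_{-1}=0$ and $\Fil_N=V$. Both lattices then contain $\xi^N(V\otimes A)$. We may therefore work in $A/\xi^N$ and localize, so that $y$ and $y'$ factor through an affine open with \'etale coordinates $T=(T_1,\dots,T_d)$.

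Let $v$ be a section of $\Fil_j$. By \eqref{griffiths}, $\partial^\alpha v$ lies in $\Fil_{j+|\alpha|}$. The same holds for the divided derivative $\partial^{[\alpha]}v=\partial^\alpha v/\alpha!$, because $V/\Fil_{j+|\alpha|}$ is torsion-free. Taylor's formula gives
\[
\xi^j\,y'^*v=\sum_\alpha \xi^j\,(y'^*T-y^*T)^\alpha\; y^*(\partial^{[\alpha]}v)\ \in\ \sum_\alpha\xi^{j+|\alpha|}\,y^*\Fil_{j+|\alpha|}.
\]
Hence one lattice contains the other, and we conclude by symmetry.
\end{proof}

\begin{proposition}\label{section prop}
For a horizontal subvariety $X\subset\scrF_{\mu,K}$, there is a unique $K$-morphism $\iota\colon X^\diamondsuit\to\Gr^\circ_{G,\mu,K}$ such that $\BB\circ\iota$ is the inclusion. It is a closed immersion into $\Gr_{G,K}$.
\end{proposition}
\begin{proof}
Let $K'/K$ be finite. A $K'$-point of the Schubert cell is a Galois stable lattice, and such a lattice is the Rees lattice of its filtration for the embedding $K'\subset\BdR(C)$; see \cite[Section~10.4]{FF18}. Classical points are dense in a rigid space, and $\Gr_G$ is separated. Thus two $K$-morphisms from a rigid space to $\Gr^\circ_{G,\mu,K}$ agree as soon as their composites with $\BB$ agree. This proves uniqueness.

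Choose a resolution of singularities $\tilde X\to X$. It is horizontal, since \eqref{griffiths} holds on a dense open subset. Locally on a perfectoid test object, a point of $\tilde X(R)$ lifts to some $y\in\tilde X(\BdR(R))$. By Lemma~\ref{taylor}, the torsor $\calE_y$ does not depend on the lift. We obtain a map $\tilde X^\diamondsuit\to\Gr^\circ_{G,\mu,K}$ over $\scrF_\mu^\diamondsuit$. Its two pullbacks to $(\tilde X\times_X\tilde X)^\diamondsuit$ agree by the first paragraph, so it descends along the v-cover $\tilde X^\diamondsuit\to X^\diamondsuit$. The resulting map is injective and has proper source.
\end{proof}

\subsection{Necessity of horizontality}

\begin{proposition}\label{converse prop}
Let $Z$ be a proper rigid space over $K$. The image of any $K$-morphism $f\colon Z^\diamondsuit\to\Gr^\circ_{G,\mu,K}$ equals $\iota(X^\diamondsuit)$ for a horizontal subvariety $X$.
\end{proposition}
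\begin{proof}
By resolution of singularities, we may assume that $Z$ is smooth. Then $\BB\circ f$ comes from a map of rigid spaces $h\colon Z\to\scrF_{\mu,K}^{\ad}$ \cite[Proposition~10.2.3]{SW20}. We show that $h$ is horizontal.

Let $\Spa(\mathcal A)\subset Z$ be an affinoid with a toric chart $T_1,\dots,T_d$. Let $R$ be the perfectoid $C$-algebra obtained by extracting all $p$-power roots of the $T_l$, and let $\gamma_1,\dots,\gamma_d$ be the standard generators of its Galois group. By \cite[Section~6]{Sch13}, there is a lift $\tau\colon\mathcal A\to\BdR(R)$ with $T_l\mapsto[T_l^\flat]$, and there is an $\mathcal A_C$-linear projection $R\to\mathcal A_C$ that is invariant under the $\gamma_l$. With $t=\log[\epsilon]$ and $\partial_l=T_l\,\partial/\partial T_l$, one has
\[
(\gamma_l-1)\tau(a)\equiv t\,\tau(\partial_la)\pmod{t^2}.
\]

Let $L$ be the lattice over $\BdR(R)$ defined by $f$ in a representation $V$. It is stable under the $\gamma_l$. For $v\in\Fil_jV(\mathcal A)$, there is $w\in V\otimes\BdR(R)$ with $t^j(\tau(v)+tw)\in L$. Applying $\gamma_l-1$ shows that
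\[
\partial_lv+(\gamma_l-1)\theta(w)\in\Fil_{j+1}V\otimes_{\mathcal A}R.
\]
The projection to $\mathcal A_C$ kills the second summand. Hence $\partial_lv\in\Fil_{j+1}V$.

The image $X$ of $h$ is a closed algebraic subvariety by the proper mapping theorem and GAGA. It is horizontal by generic smoothness. Finally, $f=\iota\circ h$ by the uniqueness shown in the proof of Proposition~\ref{section prop}.
\end{proof}

\section{The determinant line bundle}\label{determinant section}

The aim of this section is to construct a model of $X$ with a line bundle that interpolates between $\calL$ and $\calN$ (Proposition~\ref{model prop}).

Fix a horizontal subvariety $X$ and a closed embedding $\rho\colon\calG\to\GL_n$, and put $V=F^n$. The map $\bbM_{\calG,\mu,O_K}\to\Gr_{\GL_n,O_K}$ is injective on geometric points and has proper source. So it is a closed immersion, and $\bbM_{\calG,X}$ is also the closure of $X^\diamondsuit$ in $\Gr_{\GL_n,O_K}$. Multiplying all lattices by a fixed power of $\xi$, we arrange that $\Fil_{-1}V=0$ and $\Fil_NV=V$. The \emph{Griffiths bundle} is
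\[
\calL=\bigotimes_{i=1}^N\det(V/\Fil_{i-1}V)\big|_X.
\]
It is ample, because $\scrF_\mu$ embeds into a partial flag variety of $V$.

Let $Y$ be the perfect $\kappa$-scheme of lattices between $\pi^NW_O^n$ and $W_O^n$. We use the following theorem of Bhatt--Scholze \cite[Sections~5, 8 and~9]{BS17}. The scheme $Y$ is the perfection of a projective variety, and it carries an ample line bundle $\calN$ with the following property. For a perfect ring $D$ and a chain $W_O(D)^n=L_0\supset\dots\supset L_N$ whose successive quotients are finite projective $D$-modules, there is a natural isomorphism
\begin{equation}\label{BS formula}
\calN|_{L_N}\cong\bigotimes_{i=1}^N\det\nolimits_D(L_{i-1}/L_i).
\end{equation}

\subsection{Integral lattice chains}
Let $S=\Spa(R,R^+)$ be totally disconnected, and let $y\colon S\to X^\diamondsuit$ be a map. Let $L\subset L_0=\BdR(R)^n$ be the lattice given by $\iota(y)$, and put $L_i=L+\xi^iL_0$. Since $L$ has constant relative position, the $L_i$ are lattices with $L_N=L$, and
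\begin{equation}\label{graded pieces}
Q_i:=L_{i-1}/L_i=y^*(V/\Fil_{i-1}V)\{i-1\}.
\end{equation}
Here $\{1\}$ denotes the twist by the invertible $R^+$-module $\xi A(R^+)/\xi^2A(R^+)$.

\begin{lemma}\label{integral chain}
The $A(R^+)$-modules $L_i^+=L_i\cap A(R^+)^n$ are finite projective, and their base changes to $\BdR(R)$ are the $L_i$. The quotients $Q_i^+=L_{i-1}^+/L_i^+$ are finite projective $R^+$-modules with $Q_i^+[\varpi^{-1}]=Q_i$. Their formation commutes with maps of totally disconnected spaces.
\end{lemma}
\begin{proof}
We argue by induction on $i$. The module $Q_i$ is a projective quotient of $(L_{i-1}^+/\xi)[\varpi^{-1}]$. Apply Lemma~\ref{integral points} to a Grassmannian of $L_{i-1}^+/\xi$. It shows that the image $Q_i^+$ of $L_{i-1}^+$ in $Q_i$ is finite projective over $R^+$ and compatible with base change. As an $A(R^+)$-module, $Q_i^+$ is perfect of projective dimension at most one. So the kernel $L_i^+$ is finite projective. The sequence
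\[
0\to L_i^+\to L_{i-1}^+\to Q_i^+\to0
\]
stays exact under every base change in which $\xi$ remains a non-zero-divisor. This gives the remaining assertions.
\end{proof}

Base change of $L_N^+$ to $W_O(\bar R)$ defines a point
\[
\phi(y)\in Y(\bar R).
\]
By \eqref{graded pieces}, the invertible $R^+$-module
\[
\calL_y^+=\bigotimes_{i=1}^N\det\big(Q_i^+\{1-i\}\big)
\]
is a lattice in $y^*\calL$. The twist $\bar R\{1\}$ is trivialized by $\pi$, so \eqref{BS formula} yields an isomorphism
\begin{equation}\label{reduction iso}
\calL_y^+\otimes_{R^+}\bar R\cong\phi(y)^*\calN .
\end{equation}
All of these are natural in $y$. In particular they are defined at the geometric points of $X^{\ad}$.

\subsection{Descent to a model}
By \cite[Proposition~11.24]{Sch17}, there is a strictly totally disconnected space $S$ with an open surjection $S\to X^\diamondsuit$. We use it as follows. Suppose that a property of geometric points of $X^{\ad}$ is insensitive to field extensions and defines an open subset of $S$. Then it defines an open subset of $X^{\ad}$.

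\begin{lemma}\label{local lemma}
There are an integer $e\geq1$, sections $\sigma_0,\dots,\sigma_r$ of $\calN^e$ that define a closed immersion $Y\to(\bbP^r_\kappa)^{\pf}$, and a finite cover of $X^{\ad}$ by quasi-compact open subsets $U$, each equipped with a generator $\ell_U$ of $\calL^e|_U$ and functions $b_{U,0},\dots,b_{U,r}\in\calO^+(U)$, such that for every geometric point $y$ of $U$:
\begin{enumerate}
\item $\ell_U(y)$ generates $(\calL_y^+)^e$;
\item $(b_{U,i}\ell_U)(y)$ reduces to $\phi(y)^*\sigma_i$ under \eqref{reduction iso}.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $x\in X^{\ad}$ have completed residue field $(H,H^+)$. Let $y$ be a geometric point above $x$ with values in a completed algebraic closure $(C',C'^+)$ of $H$.

We first arrange (1). Choose a generator $\ell$ of $\calL$ near $x$ and write $\calL^+_y=C'^+c\,\ell$. The value group of $C'^+$ is the divisible hull of that of $x$. Hence $|c|^e=|u(x)|$ for some $e\geq1$ and some invertible function $u$ near $x$. The locus in $S$ where $u\ell^e$ generates the $e$-th power of the lattice is defined by an equation $|f|=1$, so it is open. Thus $u\ell^e$ satisfies (1) on a neighborhood of $x$. By quasi-compactness, we obtain a finite cover with a common exponent $e$. After replacing $e$ by a multiple, we choose the sections $\sigma_i$.

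We now arrange (2). Suppose that $x\in U$. For geometric points $y'$ of $U$, define $a_i(y')$ by
\[
\phi(y')^*\sigma_i=a_i(y')\,\ell_U(y').
\]
On the preimage of $U$ in $S$, the function $a_i$ is locally the reduction of a section of $\calO^+$. Apply naturality to the rank one generization of $y$. It shows that the image of $a_i(y)$ in the residue field $C'^\circ/C'^{\circ\circ}$ is fixed by the absolute Galois group of $H$. Therefore $a_i(y)^q$ lies in $H^\circ/H^{\circ\circ}$ for some power $q$ of $p$.

Since $a_i(y)^q$ also lies in $C'^+/C'^{\circ\circ}$, it is the class of an element of $H^+$. By density it is the class of a section $b_i$ of $\calO^+$ near $x$. On $S$, the equality $a_i^q=b_i$ says that a certain function $f$ is topologically nilpotent. This is the union of the open conditions $|f|^m\leq|\varpi|$. So the equality holds on a neighborhood of $x$.

Finally, we pass to a finite refinement of the cover with a common $q$, and replace $(e,\ell_U,\sigma_i)$ by $(qe,\ell_U^q,\sigma_i^q)$. The sections $\sigma_i^q$ still define a closed immersion of perfect schemes.
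\end{proof}

\begin{proposition}\label{model prop}
There is a flat projective $O_K$-model $\calZ$ of $X$ with line bundles $\scrL$ and $\scrA$ such that:
\begin{enumerate}
\item $\scrL_K=\calL^e$, and $\scrA$ is ample with $\scrA_K=\scrL_K^d$ for some $d\geq1$;
\item each $U$ is the generic fiber of an open subset $\mathfrak U$ of the formal completion of $\calZ$, on which $\ell_U$ generates $\scrL$ and the $b_{U,i}$ are regular;
\item the $b_{U,i}\ell_U$ glue to sections $\tau_0,\dots,\tau_r$ that generate $\scrL$ on the reduced special fiber of $\calZ$.
\end{enumerate}
\end{proposition}
\begin{proof}
Start with the closure of $X$ in a projective space over $O_K$, embedded by a power of $\calL$. The functions $b_{U,i}$ on $U$ and $\ell_U/\ell_{U'}$ on $U\cap U'$ are power-bounded and finite in number. By Raynaud's theory \cite[Sections~8.2 and~8.4]{Bos14}, there is an admissible blow-up $\calZ$ on which the $U$ come from open subsets $\mathfrak U$ and all these functions are regular. Being a blow-up in the special fiber, $\calZ$ has an ample line bundle $\scrA$ whose generic fiber is a power of $\calL^e$.

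The cocycle $\ell_U/\ell_{U'}$ defines a line bundle on the formal completion. By formal and rigid GAGA, it comes from a line bundle $\scrL$ on $\calZ$ with generic fiber $\calL^e$. Every closed point of $\calZ_\kappa$ is the specialization of a point of $X^{\ad}$. So (3) follows from Lemma~\ref{local lemma}(2), since the $\sigma_i$ have no common zero.
\end{proof}

\section{Representability}\label{representability section}

We keep the notation of Section~\ref{determinant section}. If $M$ is a projective model of $X$, then a geometric point $y\colon\Spa(C',C'^+)\to X^{\ad}$ extends to a $C'^+$-point of $M$. We write $\bar y\in M(\bar C')$ for its reduction.

\subsection{Lifting the projective coordinates}

\begin{proposition}\label{contraction prop}
There is a flat projective $O_K$-model $M$ of $X$ with a closed immersion $i\colon M_\kappa^{\pf}\to Y$ such that
\begin{equation}\label{compatibility}
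i(\bar y)=\phi(y)\qquad\text{for every geometric point $y$ of $X^{\ad}$.}
\end{equation}
It carries an ample line bundle that restricts to $\calL^{eq}$ on $X$ and to $i^*\calN^{eq}$ on $M_\kappa^{\pf}$, for some power $q$ of $p$.
\end{proposition}
\begin{proof}
Multiplying the identification $\scrA_K=\scrL^d_K$ by a power of $\varpi$, we may assume that $\scrA\subset\varpi\scrL^d$. Then $\scrA=\scrL^d(-\Delta)$ for an effective Cartier divisor $\Delta$ whose support is the whole special fiber.

By Proposition~\ref{model prop}(3), $\scrL$ is nef on $\calZ_\kappa$. Fujita's vanishing theorem \cite{Fuj83} provides an $m\geq1$ such that $H^1(\calZ_\kappa,\scrA^m\otimes\scrL^a)=0$ for all $a\geq0$. By Nakayama's lemma, the same vanishing holds on $\calZ$. Hence the restriction map
\begin{equation}\label{surjectivity}
H^0(\calZ,\scrL^q)\longrightarrow H^0(m\Delta,\scrL^q)
\end{equation}
is surjective for all $q\geq md$.

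On the noetherian scheme $m\Delta$, the prime $p$ is nilpotent. For fixed $i$, the local sections $b_{U,i}\ell_U$ differ there by nilpotent sections. So their $q$-th powers glue on $m\Delta$ once $q$ is a large enough power of $p$. Fix such a $q\geq md$ for which $\scrL^q_K$ is very ample. By \eqref{surjectivity}, there are sections $s_0,\dots,s_r\in H^0(\calZ,\scrL^q)$ that restrict to $\tau_0^q,\dots,\tau_r^q$. They have no common zero in the special fiber, hence none at all.

Let $t_1,\dots,t_{r'}$ be a basis of $H^0(\calZ,\scrL^q)$, and consider the morphism
\[
\psi=[s_0:\dots:s_r:\varpi t_1:\dots:\varpi t_{r'}]\colon\calZ\longrightarrow\bbP^{r+r'}_{O_K}.
\]
It is a closed immersion on the generic fiber. Its scheme-theoretic image $M$ is therefore a flat projective model of $X$. We also have the closed immersion
\[
\varepsilon=[\sigma_0^q:\dots:\sigma_r^q:0:\dots:0]\colon Y\longrightarrow(\bbP_\kappa^{r+r'})^{\pf}.
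\]
Lemma~\ref{local lemma} gives $\bar y=\varepsilon(\phi(y))$ for every geometric point $y$. Every closed point of $M_\kappa$ is a specialization, so $M_\kappa^{\pf}$ is contained in $\varepsilon(Y)$. We take $i=\varepsilon^{-1}$ and the line bundle $\calO_M(1)$.
\end{proof}

\subsection{Proof of the main result}\label{proof section}

\begin{theorem}\label{main theorem}
For $M$ as in Proposition~\ref{contraction prop}, the map $\iota$ extends to an isomorphism $M^\diamondsuit\cong\bbM_{\calG,X}$, which is given by $i$ on special fibers.
\end{theorem}
\begin{proof}
Choose a surjection $y\colon S=\Spa(R,R^+)\to X^\diamondsuit$ with $S$ totally disconnected. Lemmas~\ref{integral points} and~\ref{v-cover} give a v-cover
\[
\alpha\colon\Spd(R^+)\to M^\diamondsuit.
\]
The lattice $L_N^+$ of Lemma~\ref{integral chain} gives a map
\[
\beta\colon\Spd(R^+)\to\Gr_{\GL_n,O_K}.
\]

On the generic fiber $S$, we have $\beta=\iota\circ\alpha$. On the special fiber, $\alpha$ and $\beta$ are induced by $\bar y\in M(\bar R)$ and $\phi(y)\in Y(\bar R)$. The ring $\bar R$ embeds into the product of the rings $\bar C'$ attached to the geometric points of $S$, and $Y$ is separated. So \eqref{compatibility} implies $i(\bar y)=\phi(y)$. Thus $\beta=i\circ\alpha$ on the special fiber.

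It follows that the two pullbacks of $\beta$ to $\Spd(R^+)\times_{M^\diamondsuit}\Spd(R^+)$ agree on all geometric points. They are equal because $\Gr_{\GL_n}$ is separated. Hence $\beta$ descends to a map
\[
M^\diamondsuit\longrightarrow\Gr_{\GL_n,O_K},
\]
given by $\iota$ and $i$ on the two fibers. This map is injective on geometric points and has proper source, so it is a closed immersion. The generic fiber is dense in $M^\diamondsuit$. The image is therefore the closure of $\iota(X^\diamondsuit)$, which is $\bbM_{\calG,X}$.
\end{proof}

This proves Theorem~\ref{main intro}. In Corollary~\ref{chow intro}, it gives the implication from (3) to (2). That (2) implies (1) is clear, and (1) implies (3) by Proposition~\ref{converse prop}.

\section{Comparison with characteristic \texorpdfstring{$p$}{p}}

In this section we prove Theorem~\ref{tilting intro}. Let $\calH$ be a reductive model of $G$ over $O$, and let $\calG$ be its dilatation along a parabolic subgroup $Q$ of the special fiber. Over a flat $O$-algebra, a $\calG$-torsor is the same as an $\calH$-torsor together with a $Q$-reduction modulo $\pi$ \cite[Section~4]{MRR20}.

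We take $K=\breve F$. Let $\calX\subset\scrF_{\mu,\breve O}$ be a smooth closed subscheme with horizontal generic fiber $X$. Put $M=M_{\calG,X}$, let $M^\flat$ be as in the introduction, and fix $\xi=\pi-[\pi^\flat]$.

For $x\in\calX(\bar k)$, choose a lift $\tilde x\in\calX(\breve O)$. By Lemma~\ref{taylor}, the torsor $(\tilde x,\pi)^*\calR$ defines a point $\calE_x\in\Fl_\calH(\bar k)$ that does not depend on the lift. Its reduction modulo $\pi$ is the fiber of $\calR$ at $(x,0)$. So we obtain a map
\[
j_{\tilde x}\colon(\calR/Q)^{\pf}_{(x,0)}\longrightarrow\Fl_{\calG,\bar k},
\]
which is an isomorphism onto the fiber of $\Fl_\calG\to\Fl_\calH$ over $\calE_x$. This map does depend on $\tilde x$.

\begin{theorem}\label{tilting theorem}
Let $\Lambda$ be a finite ring of order prime to $p$.
\begin{enumerate}
\item One has $\bbM_{\calH,X}=\calX^\diamondsuit$, embedded on special fibers by $x\mapsto\calE_x$.
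\item The map $j_{\tilde x}$ identifies the perfected fiber of $M^\flat$ over $(x,0)$ with the fiber of $M_{\bar k}^{\pf}$ over $\calE_x$. Zariski locally over $\calX_{\bar k}$, the scheme $M_{\bar k}^{\pf}$ is isomorphic to the perfected zero fiber of $M^\flat$.
\item For $b\in M^\flat(\bar k)$ over $(x,0)$ and $z=j_{\tilde x}(b)$, one has $(R\Psi_M\Lambda)_z\cong(R\Psi_{M^\flat}\Lambda)_b$.
\item If the zero fiber of $M^\flat$ is reduced, then the normalization of $M$ also represents $\bbM_{\calG,X}$.
\end{enumerate}
\end{theorem}

The proof presents a residue disc of $\calX$ in characteristic zero and one in characteristic $p$ as two quotients of the same v-sheaf. Correspondences of this kind were used by Gleason \cite{Gle21} to compare local models with moduli of shtukas.

\subsection{Two quotients of a Witt vector disc}
Consider the v-sheaf of abelian groups over $\Spd C$ given by
\[
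\bbI(R,R^+)=\bigcup_{m\geq0}\big[(\pi^\flat)^{1/p^m}\big]\,A(R^+).
\]
Reduction modulo $\xi$ and modulo $\pi$ map it onto $R^{\circ\circ}$ and $R^{\flat\circ\circ}$, respectively. We obtain surjections onto the open unit polydiscs over $C$ and over $C^\flat$:
\begin{equation}\label{roof}
\bbD_C^d\xleftarrow{\ \theta\ }\bbI^d\xrightarrow{\ \flat\ }\bbD_{C^\flat}^d.
\end{equation}

\begin{lemma}\label{acyclic}
Let $U$ be an open subset of one of the two polydiscs, and let $\tilde U\subset\bbI^d$ be its preimage. Then $R\Gamma(U,\Lambda)=R\Gamma_v(\tilde U,\Lambda)$.
\end{lemma}
\begin{proof}
Both $\xi$ and $\pi$ are non-zero-divisors modulo $[(\pi^\flat)^{1/p^m}]$. Hence the kernels in \eqref{roof} are $\xi\bbI^d$ and $\pi\bbI^d$. The pullback of either map to an affinoid perfectoid space $S$ is therefore isomorphic to $\bbI^d\times S\to S$.

By Teichm\"uller expansion, the sheaf $A(R^+)^d$ is an inverse limit of closed polydiscs. These are $\Lambda$-acyclic over $S$, and so is their limit \cite[Proposition~14.9]{Sch17}. Since $\bbI^d$ is an increasing union of copies of this limit, we get $R\Gamma_v(\bbI^d\times S,\Lambda)=R\Gamma_v(S,\Lambda)$. The lemma follows by v-descent, because \'etale cohomology and v-cohomology agree on $U$ \cite[Section~14]{Sch17}.
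\end{proof}

Fix $x$ and $\tilde x$, and choose coordinates $\widehat\calO_{\calX,x}=\breve O[\![T_1,\dots,T_d]\!]$ that vanish at $\tilde x$. They identify $\bbD_C^d$ with the residue disc of $x$ in $X_C$. They also identify $\bbD_{C^\flat}^d$ with the residue disc of $x$ in $\calX_{\bar k}\otimes C^\flat$. We regard the latter variety as the geometric generic fiber of $M^\flat$, via $s\mapsto\xi\bmod\pi$. Rank one points of the two discs then specialize to points of $M$ and of $M^\flat$. We denote both specialization maps by $\mathrm{sp}$.

\begin{lemma}\label{specialization lemma}
For every geometric point $a\in\bbI^d(C',O_{C'})$, one has
\[
\mathrm{sp}(\theta(a))=j_{\tilde x}\big(\mathrm{sp}(a^\flat)\big).
\]
\end{lemma}
\begin{proof}
Put $A=A(O_{C'})$, and let $k'$ be the residue field of $C'$. The point $a$ defines $y\in\calX(A)$, and hence the $\calH$-torsor $\calE_y=(y,\xi)^*\calR$. Modulo $\pi$, the pair $(y,\xi)$ is an $O_{C'^\flat}$-point of $\calX_{\bar k}\times\bbA^1$ at which $s\neq0$. By properness, it lifts uniquely to $M^\flat$. This lift is a $Q$-reduction $\sigma$ of $\calE_y$ modulo $\pi$, and its closed point is $\mathrm{sp}(a^\flat)$.

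After inverting $\xi$, the reduction $\sigma$ is the one given by the trivialization. So $(\calE_y,\sigma)$ is a $\calG$-torsor over $A$ that is trivialized over $A[\xi^{-1}]$. It defines a map $\Spd O_{C'}\to\Gr_\calG$. On the generic fiber this map is $\iota(\theta(a))$, by the construction of $\iota$. By separatedness and Theorem~\ref{main theorem}, its value on the special fiber is $\mathrm{sp}(\theta(a))$.

On the other hand, $A\to W_O(k')$ kills $\bbI(C',O_{C'})$, so it sends $(y,\xi)$ to $(\tilde x,\pi)$. The value on the special fiber is therefore $j_{\tilde x}(\mathrm{sp}(a^\flat))$.
\end{proof}

\subsection{Proof of Theorem~\ref{tilting theorem}}
(1) Let $(R^\sharp,R^{\sharp+})$ be any untilt over $\breve O$. Locally, a point of $\calX(R^{\sharp+})$ lifts to $W_O(R^+)$ by smoothness. By Lemma~\ref{taylor}, the associated torsor does not depend on the lift. This gives a map $\calX^\diamondsuit\to\Gr_{\calH,\breve O}$ extending $\iota$. It is injective on geometric points, since a filtration can be recovered from its Rees lattice. So it is a closed immersion, and its image is $\bbM_{\calH,X}$.

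(2) By (1), the map $\Gr_\calG\to\Gr_\calH$ sends $M^\diamondsuit$ to $\calX^\diamondsuit$. Since $M$ is flat, its $\bar k$-points over $\calE_x$ are the specializations of the points of $\bbD_C^d(C)$. Since $M^\flat$ is flat over $\bbA^1$, its $\bar k$-points over $(x,0)$ are the specializations of the points of $\bbD^d_{C^\flat}(C^\flat)$. Both maps in \eqref{roof} are surjective on $(C,O_C)$-points. So the first assertion follows from Lemma~\ref{specialization lemma}.

Now let $\Spec D\subset\calX_{\bar k}$ be an affine open. Lift the tautological $D^{\pf}$-point of $\calX$ to $W_O(D^{\pf})$. The maps $j_{\tilde x}$ then form an isomorphism of perfected flag bundles over $\Spec D^{\pf}$. It matches the $\bar k$-points of the two closed subschemes in question, and hence the subschemes themselves.

(3) Let $T_z\subset\bbD^d_C$ and $T_b\subset\bbD_{C^\flat}^d$ be the open tubes of $z$ and $b$. They consist of the points whose rank one generization specializes to $z$ and to $b$, respectively. By Lemma~\ref{specialization lemma}, they have the same preimage in $\bbI^d$. Lemma~\ref{acyclic} gives
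\[
R\Gamma(T_z,\Lambda)\cong R\Gamma(T_b,\Lambda).
\]
By Berkovich's theorem \cite[Corollary~3.5]{Ber96} and the comparison in \cite[Section~8.3]{Hub96}, the cohomology of the open tube of a closed point is the stalk of the nearby cycles at that point.

(4) A flat morphism with geometrically reduced fibers has connected Milnor fibers. So $R^0\Psi_{M^\flat}\Lambda=\Lambda$, and by (2) and (3) also $R^0\Psi_M\Lambda=\Lambda$. The generic fiber of the strict localization of $M$ at a closed point is thus connected. It is also regular, hence irreducible. Therefore $M$ is geometrically unibranch, and its normalization is a universal homeomorphism. \qed

\end{document}
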